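\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\mathbb S}
\newcommand{\Pj}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BD}{\mathrm{BD}}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}
\title{Boundedness and exponential integrability of displacements in perfect plasticity\footnotetext{2020 Mathematics Subject Classification: 49N60, 74C05, 74G40, 35B65.}\footnotetext{Keywords: Hencky plasticity, bounded deformation, local boundedness, level sets, linear growth}}
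\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether the displacement of an elastic, perfectly plastic body is locally bounded, a question to which no truncation argument applies because the energy sees only the symmetric gradient. For Hencky plasticity with the von Mises criterion in the plane we show that the answer is yes, for every minimizer. The proof gives a uniform lower bound for the measure of level sets, by transporting large values along segments on which the stress makes one component of the displacement almost monotone. It also covers the area-type functional on $\BD$, whose planar minimizers are therefore Sobolev maps. In three dimensions we do not reach boundedness, but we raise the known integrability from $L^{3/2+\delta}$ to an exponential class, and in particular to every finite exponent.
\end{abstract}

\section{Introduction}\label{sec:intro}
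Let $\Omega\subset\R^d$ with $d\gs2$ be a bounded Lipschitz domain and $f\in W^{2,d}(\Omega;\R^d)$ a body force. For $u\in\BD(\Omega)$, the space of integrable vector fields whose symmetric gradient $Eu$ is a finite measure, write $Eu=\eps\dd x+E^su$ for the Lebesgue decomposition. We study local minimizers (see Definition \ref{def:min}) of
\begin{equation}\label{eq:energy}
\mathcal F(u)=\int_\Omega W(\eps)\dd x+|E^su|(\Omega)-\int_\Omega f\cdot u\dd x,\qquad W(M)=w(|\Pj M|)+\frac\kappa2|\Pj^\perp M|^2 .
\end{equation}
Here $M$ ranges over the space $\Sym$ of symmetric matrices with the Frobenius norm, $\Pj$ is either the identity of $\Sym$ or the orthogonal projection onto trace-free matrices, $\Pj^\perp=\Id-\Pj$ and $\kappa>0$. The function $w\in C^{1,1}(\R)$ is even and convex, with
\begin{equation}\label{eq:w}
\lim_{t\to+\infty}w'(t)=1\quad\text{and}\quad w''(t)\ls\frac{\Lambda}{1+|t|}\ \text{ for a.e. }t .
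\end{equation}
No lower bound on $w''$ is imposed. The trace-free projection together with $w'(t)=\min(\ell t,1)$ for $t\gs 0$ and some $\ell>0$ gives \emph{Hencky plasticity} with the von Mises criterion, the yield stress being normalized to one. The choice $\Pj=\Id$, $w(t)=\sqrt{1+t^2}$ gives the \emph{area-type functional} on $\BD$. In all cases the stress $\sigma=DW(\eps)$ satisfies
\begin{equation}\label{eq:equilibrium}
-\div\sigma=f,\qquad|\Pj\sigma|\ls1 .
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm:plane}
If $d=2$, every local minimizer $u$ of \eqref{eq:energy} belongs to $L^\infty_\loc(\Omega;\R^2)$. For $\Omega'\Subset\Omega$, the norm $\|u\|_{L^\infty(\Omega')}$ is bounded in terms of $\Omega'$, $\Omega$, $W$, $\|f\|_{W^{2,2}}$, $\|u\|_{\BD}$ and $\|\Pj^\perp Eu\|_{L^2}$ only.
\end{theorem}

It is obtained in Section \ref{sec:bounded} from Proposition \ref{prop:levelsets}, a lower bound for the measure of level sets, and Proposition \ref{prop:stability} of Section \ref{sec:prelim}, which measures how far the direction of $Eu$ is from the nearby values of the stress. Displacements may jump, and may blow up at $\partial\Omega$ (Example \ref{ex:slip}), so neither continuity nor a global bound holds in this generality.

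The existence theory for Hencky plasticity dates from the early 1980s \cite{AnzGia80,KohTem83,Tem85}. Since then regularity has mostly been a matter of the stress, which lies in $H^1_\loc$ by the work of Seregin \cite{Ser87} and of Bensoussan and Frehse \cite{BenFre93}; see also \cite{FucSer00}. For the displacement, the embedding of $\BD$ gives $u\in L^{d/(d-1)}$, and Hardt and Kinderlehrer \cite{HarKin83,HarKin86} improved the exponent locally by a small amount. To our knowledge this has remained the best integrability available, and boundedness has been open in every dimension $d\gs2$. The scalar model of antiplane shear, where one can truncate, is much better understood \cite{BabFra23}.

The same obstacle appears for convex integrands of linear growth on $\BD$. Under sufficiently strong lower bounds on $D^2W$, Sobolev regularity and higher integrability are proved in \cite{GmeKri19,Gme20}, but these bounds exclude both of our examples. Beck, Eitler and Gmeineder \cite{BecEitGme24} reach the area-type functional, under the hypothesis that the minimizer is locally bounded. Theorem \ref{thm:plane} removes this hypothesis in the plane (Corollary \ref{cor:sobolev}).

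The level-set form of our main estimate follows the work of Bredies, Iglesias and Mercier on scalar total variation regularization \cite[Secs.~2.1 and 3]{BreIglMer23}. They prove boundedness without a maximum principle: the equality satisfied by the dual variable survives slicing, slicing shows that every nontrivial level set has at least a fixed measure, and an integrable function cannot have such level sets at arbitrarily large heights. They slice with the coarea formula and then use the isoperimetric inequality. In $\BD$ there is no coarea formula, and the natural slices are lines \cite{AmbCosDal97}. Along a line of direction $\xi$ the component $u\cdot\xi$ is monotone as long as $Eu\,\xi\cdot\xi$ keeps its sign, a fact familiar from slip-line theory \cite{Hil50} and from the local boundedness of monotone maps \cite{AlbAmb99}. The point we add is that a suitable $\xi$ can always be found at a small angle $\alpha$ from the value of $u$ itself, so that $|u|$ loses only a factor $1+O(\alpha^2)$ along the line. These losses can be summed over all scales.

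In Section \ref{sec:higher} we apply the same lower bound in higher dimensions, where it yields:

\begin{theorem}\label{thm:higher}
Let $u$ be a local minimizer of \eqref{eq:energy}. If $d=3$, then for each $\Omega'\Subset\Omega$ there is $c>0$ with
\[\int_{\Omega'}\exp\big(c|u|^{1/4}\big)\dd x<\infty .\]
If $d\gs4$, then $u\in L^q_\loc(\Omega;\R^d)$ for all $q<d/(d-3)$.
\end{theorem}

Whether three-dimensional displacements are locally bounded is not decided here; Remark \ref{rem:open} indicates where the argument stops.

\section{Preliminaries}\label{sec:prelim}
\begin{definition}\label{def:min}
Let $U(\Omega)=\{u\in\BD(\Omega)\mid\Pj^\perp Eu\in L^2(\Omega;\Sym)\}$. We call $u\in U(\Omega)$ a local minimizer if $\mathcal F(u)\ls\mathcal F(u+v)$ for all $v\in U(\Omega)$ with compact support in $\Omega$.
\end{definition}

Solutions of the usual relaxed boundary value problems \cite{Tem85} are local minimizers. From now on $u$ is a fixed local minimizer. Constants $c,C>0$ may depend on $d$, $W$, the domains and exponents involved, and bounds for $\|f\|_{W^{2,d}}$, $\|u\|_{\BD}$ and $\|\Pj^\perp Eu\|_{L^2}$. They never depend on points or scales. Note that $f$ is bounded.

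We fix a radial $\varphi\in C_c^\infty(B(0,1))$ with $\varphi\gs0$, $\int\varphi=1$ and $\varphi\gs c$ on $B(0,1/2)$, and write $\varphi_\rho=\rho^{-d}\varphi(\cdot/\rho)$ and $h_\rho=\varphi_\rho\ast h$ for functions and measures $h$. The following standard facts will be used.
\begin{itemize}
\item $\BD(\Omega)$ embeds in $L^{d/(d-1)}$, and on a ball $B$ of radius $r$ the $L^1(B)$ distance of $u$ from the infinitesimal rigid motions is at most $Cr|Eu|(B)$ \cite[Ch.~II]{Tem85}. Since radial mollification fixes affine maps, summing over a cover by balls of radius $\rho$ gives, for $\Omega'\Subset\Omega$ and small $\rho$,
\begin{equation}\label{eq:approx}\|u-u_\rho\|_{L^1(\Omega')}\ls C\rho .\end{equation}
\item Let $B$ be a ball and $1<q<\infty$. Every $h\in L^q(B)$ of mean zero is the divergence of a field in $W^{1,q}_0(B;\R^d)$ (Bogovski\u\i). Dually, if $p\in L^2(B)$ has mean $\bar p$ and $\nabla p\in W^{-1,q}(B)$, then $\|p-\bar p\|_{L^q(B)}\ls C\|\nabla p\|_{W^{-1,q}(B)}$ (Ne\v cas), with $C$ independent of $B$ when $W_0^{1,q'}(B)$ is normed by the gradient. See \cite[Ch.~III]{Gal11}.
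\end{itemize}

\subsection{Stress, pairings, and slicing}
Write $E^su=g|E^su|$ with $|g|=1$. Since $u\in U(\Omega)$, we have $\Pj g=g$. The stress $\sigma=DW(\eps)$ has components
\[\Pj\sigma=w'(|\Pj\eps|)\frac{\Pj\eps}{|\Pj\eps|},\qquad\Pj^\perp\sigma=\kappa\,\Pj^\perp\eps ,\]
the first being zero where $\Pj\eps=0$. The next lemma is the classical optimality condition \cite{KohTem83,HarKin83}, in the form we need. The symbol $\odot$ denotes the symmetrized tensor product.

\begin{lemma}\label{lem:optimality}
The stress satisfies \eqref{eq:equilibrium} and belongs to $L^q_\loc$ for all $q<\infty$. For every $\psi\in C^\infty_c(\Omega)$,
\begin{equation}\label{eq:pairing}
\int\psi\,\sigma:\eps\dd x+\int\psi\dd|E^su|=\int\psi f\cdot u\dd x-\int\sigma:(u\odot\nabla\psi)\dd x .
\end{equation}
\end{lemma}
\begin{proof}
Let $v\in U(\Omega)$ have compact support and $Ev=\eps_v\dd x+\psi E^su$. By dominated convergence $t\mapsto\mathcal F(u+tv)$ is differentiable at $0$, so
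\begin{equation}\label{eq:EL}\int\sigma:\eps_v\dd x+\int\psi\dd|E^su|=\int f\cdot v\dd x .\end{equation}
Smooth $v$, with $\psi=0$, give \eqref{eq:equilibrium}. If $\Pj=\Id$, then $\sigma$ is bounded and $v=\psi u$ gives \eqref{eq:pairing}.

Otherwise $\sigma=\Pj\sigma+pI$ with $p\in L^2$ and $\nabla p=-f-\div\Pj\sigma$, and Ne\v cas' inequality gives $p\in L^q_\loc$. By a partition of unity we may assume that $\psi$ is supported in a ball $B\Subset\Omega$. Choose $b\in W_0^{1,d/(d-1)}(B;\R^d)$ such that $\div b-u\cdot\nabla\psi$ is constant in $B$. Then $v=\psi u-b$ belongs to $U(\Omega)$. Since $\sigma\in L^d(B)$, we have $\int\sigma:Eb=\int f\cdot b$ by density, and \eqref{eq:EL} becomes \eqref{eq:pairing}.
\end{proof}

We introduce the finite measure
\[\mu=(1+|\Pj\eps|)\dd x+|E^su|\]
and a Borel field $\tau$ with $|\tau|\ls1$ that equals $\Pj\sigma$ Lebesgue-a.e.\ and equals $g$ at $|E^su|$-a.e.\ point. Fix $t_0>0$ with $w'(t_0)=1/2$ and put
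\[e=\Pj^\perp\eps+1_{\{|\Pj\eps|\ls t_0\}}\Pj\eps,\qquad\lambda=1_{\{|\Pj\eps|>t_0\}}\frac{|\Pj\eps|}{w'(|\Pj\eps|)}\dd x+|E^su| .\]
Then
\begin{equation}\label{eq:split}
Eu=e\dd x+\tau\lambda,\qquad0\ls\lambda\ls2\mu,\qquad|\tau|\gs\tfrac12\quad\lambda\text{-a.e.},\qquad e\in L^q_\loc\text{ for all }q<\infty .
\end{equation}
Only mollifications of $u$ will be sliced, and for these it suffices to know that for $\xi\in\R^d$ and $s\in\{-1,1\}$,
\begin{equation}\label{eq:slice}
\frac{\mathrm d}{\mathrm dt}\,u_\rho(y+st\xi)\cdot\xi=s\,(Eu)_\rho(y+st\xi)\,\xi\cdot\xi .
\end{equation}

\subsection{Stability of the stress under mollification}
We compare the value of $\tau$ at a point with the stress around that point, through
\[a_\rho(x)=\left(\int\varphi_\rho(x-y)\,|\Pj\sigma(y)-\tau(x)|^2\dd y\right)^{1/2}.\]
The function $a_\rho$ is controlled by the defect in the Fenchel--Young inequality. As usual, $W^\ast$ is the convex conjugate of $W$.

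\begin{lemma}\label{lem:gap}
Let $M,\Sigma\in\Sym$ with $|\Pj\Sigma|\ls1$. Then
\[W(M)+W^\ast(\Sigma)-\Sigma:M\gs c\,(1+|\Pj M|)\,|\Pj\Sigma-\Pj DW(M)|^2 .\]
If $G=\Pj G$ and $|G|=1$, then $1-\Sigma:G\gs\frac12|\Pj\Sigma-G|^2$.
\end{lemma}
\begin{proof}
Let $m=1+|\Pj M|$, $Z=\Pj\Sigma-\Pj DW(M)$ and $H=\gamma mZ$ with $0<\gamma\ls1/4$, so that $|H|\ls m/2$. The Hessian of $w(|\cdot|)$ at a point of norm $t$ has eigenvalues $w''(t)$ and $w'(t)/t$, both at most $C/(1+t)$ by \eqref{eq:w}. Hence
\[W(M+H)\ls W(M)+DW(M):H+C|H|^2/m .\]
Since $W^\ast(\Sigma)\gs\Sigma:(M+H)-W(M+H)$, the left hand side of the claim is at least $(\gamma-C\gamma^2)m|Z|^2$, and we take $\gamma$ small. The second claim follows by expanding the square.
\end{proof}

\begin{prop}\label{prop:stability}
For every $\Omega''\Subset\Omega$ and all sufficiently small $\rho>0$,
\begin{equation}\label{eq:stability}\int_{\Omega''}a_\rho^2\dd\mu\ls C\rho^2 .\end{equation}
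\end{prop}
\begin{proof}
Let $\psi=\chi^2$, where $\chi\in C_c^\infty(\Omega;[0,1])$ equals one on $\Omega''$. The function $h=W^\ast(\sigma)=\sigma:\eps-W(\eps)$ is integrable. Define
\[Q(\rho)=\int\psi\,\big(W(\eps)+h_\rho\big)\dd x+\int\psi\dd|E^su|-\int\psi\,\sigma_\rho:\mathrm dEu .\]
We apply Lemma \ref{lem:gap} with $\Sigma=\sigma(y)$ and $M=\eps(x)$ or $G=g(x)$, and integrate against $\psi(x)\varphi_\rho(x-y)$. This gives
\begin{equation}\label{eq:Qlower}Q(\rho)\gs c\int\psi\,a_\rho^2\dd\mu .\end{equation}
Moreover $Q(\rho)\to0$ as $\rho\to0$. Indeed,
\[\int\psi\,\sigma_\rho:\mathrm dEu=\int\psi f_\rho\cdot u-\int\sigma_\rho:(u\odot\nabla\psi),\]
which converges to the right hand side of \eqref{eq:pairing} because $\sigma\in L^d_\loc$ and $u\in L^{d/(d-1)}$.

To differentiate $Q$, let $\omega\in C_c^\infty(B(0,1))$ be the radial function with $\nabla\omega(x)=-x\varphi(x)$, and let $\omega^\rho=\rho^{-d}\omega(\cdot/\rho)$. Then
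\[\partial_\rho\varphi_\rho=\rho\,\Delta\omega^\rho,\qquad|\nabla\omega^\rho|\ls\varphi_\rho/\rho .\]
With $S=\omega^\rho\ast\sigma$ and $F=\omega^\rho\ast f=-\div S$ we obtain
\begin{equation}\label{eq:Qprime}\frac{Q'(\rho)}{\rho}=\int\Delta\psi\,(\omega^\rho\ast h)\dd x-\int\psi\,\Delta S:\mathrm dEu .\end{equation}
The first integral is bounded. For the second we use the following identity, in which repeated indices are summed and subscripts on $\psi$ denote derivatives:
\begin{equation}\label{eq:parts}
\begin{aligned}
-\int\psi\,\Delta S:\mathrm dEu={}&\int\psi_k\,\partial_kS_{ij}\dd E_{ij}u-2\int\psi_j\,\partial_kS_{ij}\dd E_{ik}u+\int\psi_{ij}S_{ij}\dd E_{kk}u\\
&+\int\psi_{ijk}S_{ij}u_k\dd x+\int\big(\psi_j\partial_kF_j-\psi_j\partial_jF_k-\psi\Delta F_k\big)u_k\dd x .
\end{aligned}
\end{equation}
Since $S$ is smooth near the support of $\psi$, it is enough to verify \eqref{eq:parts} for smooth $u$. Integrating $\int\psi\,\partial_kS_{ij}\,\partial_k\partial_ju_i$ by parts once in $x_k$ and once in $x_j$ shows that
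\[-\int\psi\,\Delta S:Eu-\int\psi_k\,\partial_kS:Eu=-\int\psi_j\,\partial_kS_{ij}\,\partial_ku_i+\int\psi\,\partial_kF_i\,\partial_ku_i .\]
In the first term on the right we substitute $\partial_ku_i=2E_{ik}u-\partial_iu_k$ and use
\[\int\psi_j\,\partial_kS_{ij}\,\partial_iu_k=-\int\psi_{ij}\,\partial_kS_{ij}\,u_k+\int\psi_j\,\partial_kF_j\,u_k .\]
One more integration by parts in $x_k$, in the term containing $\psi_{ij}$ and in $\int\psi\,\partial_kF_i\,\partial_ku_i$, gives \eqref{eq:parts}.

The last two integrals in \eqref{eq:parts} are bounded, because on the support of $\psi$ the fields $S$ and $F$ are bounded in $L^d$ and $W^{2,d}$. So is the third: either $\Pj=\Id$ and $S$ is bounded, or $S$ and $\tr Eu$ are bounded in $L^2$. For the first two, observe that
\[|\nabla\Pj S(x)|=\left|\int\big(\Pj\sigma(y)-\tau(x)\big)\otimes\nabla\omega^\rho(x-y)\dd y\right|\ls\frac{a_\rho(x)}\rho .\]
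If $\Pj\neq\Id$, the equation $\nabla\tr S=-d\,(F+\div\Pj S)$ controls the rest of $\nabla S$. In both cases $|\nabla S|\ls C(1+a_\rho/\rho)$. Now $|\nabla\psi|\ls C\chi$, $|Eu|\ls\mu+|\Pj^\perp\eps|\dd x$ and $\mathrm dx\ls\mu$. By the Cauchy--Schwarz inequality and \eqref{eq:Qlower},
\[\int|\nabla\psi||\nabla S|\dd|Eu|\ls C+\frac C\rho\Big(\int\psi\,a_\rho^2\dd\mu\Big)^{1/2}\Big(\mu(\Omega)^{1/2}+\|\Pj^\perp\eps\|_{L^2}\Big)\ls C+\frac{C\sqrt{Q(\rho)}}\rho .\]
Thus \eqref{eq:Qprime} gives $Q'\ls C(\rho+\sqrt Q)$, so the derivative of $\sqrt{Q+\rho^2}$ is bounded above. This function vanishes at $0$, whence $Q(\rho)\ls C\rho^2$, and \eqref{eq:Qlower} concludes the proof.
\end{proof}

\begin{remark}
With Lebesgue measure in place of $\mu$, estimate \eqref{eq:stability} expresses the known $H^1_\loc$ regularity of $\Pj\sigma$. The integrations by parts in \eqref{eq:parts} are those used to prove it in \cite{Ser87,BenFre93,FucSer00}, where they are applied to regularized problems. What we need in addition is the weight $\mu$, including its singular part, at each finite scale and for an arbitrary minimizer.
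\end{remark}

\section{Level sets, boundedness, and Sobolev regularity}\label{sec:bounded}
Until the proof of Theorem \ref{thm:plane} the dimension is arbitrary. We first show that near any prescribed direction there are many along which $u$ is monotone up to a controlled error. For a unit vector $\theta$, let $D_\theta$ be the unit ball of the hyperplane $\theta^\perp$, equipped with $(d-1)$-dimensional measure.

\begin{lemma}\label{lem:directions}
Let $B=B(x,3r)$ with $B(x,15r)\Subset\Omega$, let $0<\alpha\ls1$, and define on $B$ the measure
\[\beta=|e|\dd y+\alpha^{-2}a_{12r}^2\,\mu .\]
For every unit vector $\theta$ there are a set $A_\theta\subset D_\theta$ of measure at least $c$ and signs $s=s(\theta,\eta)\in\{-1,1\}$, both Borel in $(\theta,\eta)$, such that
\begin{equation}\label{eq:onesided}
s\,Eu\,\xi\cdot\xi\gs-C\beta\quad\text{as measures on }B,\quad\text{for }\xi=\theta+\alpha\eta\text{ and }\eta\in A_\theta .
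\end{equation}
\end{lemma}
\begin{proof}
Let $T$ be the average of $\Pj\sigma$ over $B$. For $y\in B$ we have $B\subset B(y,6r)$, and on the latter ball $\varphi_{12r}(y-\cdot)\gs cr^{-d}$. Jensen's inequality gives
\[|\tau(y)-T|^2\ls Ca_{12r}(y)^2 .\]
In view of \eqref{eq:split} and $|\xi|^2\ls2$, it is therefore enough to arrange that
\begin{equation}\label{eq:pointwise}s\,\tau\xi\cdot\xi\gs-C\alpha^{-2}|\tau-T|^2\quad\lambda\text{-a.e.\ in }B .\end{equation}
If $|T|<1/4$, then $|\tau-T|\gs1/4$ holds $\lambda$-a.e., and \eqref{eq:pointwise} is true with $A_\theta=D_\theta$ and $s=1$.

If $|T|\gs1/4$, consider on $\theta^\perp$ the polynomial
\[\pi(\eta)=T\xi\cdot\xi=T\theta\cdot\theta+2\alpha\,T\theta\cdot\eta+\alpha^2\,T\eta\cdot\eta .\]
At least one of its coefficients has size $c\alpha^2$ or more. Norms on polynomials of degree at most two are equivalent, so the mean of $|\pi|$ over $D_\theta$ is at least $c\alpha^2$ and also at least $c\sup_{D_\theta}|\pi|$. Hence, for a dimensional constant $c_0>0$, the set $A_\theta=\{\eta\in D_\theta\mid|\pi(\eta)|\gs c_0\alpha^2\}$ has measure at least $c$. Taking for $s$ the sign of $\pi(\eta)$, we find
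\[s\,\tau\xi\cdot\xi\gs c_0\alpha^2-2|\tau-T|\gs-\frac{|\tau-T|^2}{c_0\alpha^2}.\qedhere\]
\end{proof}

Fix $\Omega'\Subset\Omega''\Subset\Omega$. Choose $R\in(0,1)$ so small that $B(x,15R)\subset\Omega''$ for all $x\in\Omega'$ and that \eqref{eq:stability} holds for $\rho\ls12R$. Put $r_k=2^{-k}R$. Given an integer $N\gs0$, we call $\alpha_0,\dots,\alpha_N\in(0,1]$ \emph{admissible} if $\alpha_{k+1}\gs\alpha_k/2$ for $k<N$ and $\sum_k\alpha_k^2\ls2$. For such angles and $x\in\Omega'$ we set
\begin{equation}\label{eq:error}
\mathcal E_N(x)=\sum_{k=0}^N\alpha_k^{-2d}\,r_k^{1-d}\left(\int_{B(x,3r_k)}|e|\dd y+\int_{B(x,3r_k)}a_{12r_k}^2\dd\mu\right).
\end{equation}
The next proposition replaces the uniform lower bound on the measure of level sets in \cite[Prop.~1]{BreIglMer23}. Here the level has to be lowered, by a fixed factor and by the amount \eqref{eq:error}.

\begin{prop}\label{prop:levelsets}
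Let $v=u_{r_N}$. For all admissible angles and all $x\in\Omega'$,
\begin{equation}\label{eq:levelsets}
\Big|\Big\{y\in B(x,2R)\ \Big|\ |v(y)|\gs\tfrac13|v(x)|-C\mathcal E_N(x)\Big\}\Big|\gs c\,\alpha_0^{d-1}R^d ,
\end{equation}
where $c$ and $C$ are independent of $N$ and of the angles. In particular,
\begin{equation}\label{eq:markov}
|u_{r_N}(x)|\ls C\mathcal E_N(x)+C\alpha_0^{1-d}R^{-d}\|u\|_{L^1(\Omega)} .
\end{equation}
\end{prop}
\begin{proof}
For each $k$ we apply Lemma \ref{lem:directions} on $B_k=B(x,3r_k)$ with angle $\alpha_k$, and denote by $\beta_k$ the corresponding measure. Let $b_k=\varphi_{r_N}\ast\beta_k$. As $r_N\ls r_k$, we may mollify \eqref{eq:onesided}, and for the directions and signs of the lemma we get
\begin{equation}\label{eq:mollified}s\,Ev\,\xi\cdot\xi\gs-Cb_k\quad\text{in }B(x,2r_k).\end{equation}

We construct random points $Y_{N+1},Y_N,\dots,Y_0$, starting from $Y_{N+1}=x$ and taking longer and longer steps. Given $Y_{k+1}$, let $\theta=v(Y_{k+1})/|v(Y_{k+1})|$, or a fixed unit vector if $v(Y_{k+1})=0$. Choose $(t,\eta)$ uniformly in $[r_k/4,r_k/2]\times A_\theta$ and set
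\[\xi=\theta+\alpha_k\eta,\qquad Y_k=Y_{k+1}+s\,t\,\xi,\qquad I_k=\int_0^{r_k/2}b_k(Y_{k+1}+s\,t'\xi)\dd t' ,\]
with $s=s(\theta,\eta)$. The segment appearing in $I_k$ is shorter than $r_k$. By induction, $Y_{k+1}\in B(x,r_k)$ and this segment lies in $B(x,2r_k)$.

Since $\eta$ is orthogonal to $\theta$, we have $v(Y_{k+1})\cdot\xi=|v(Y_{k+1})|$ and $|\xi|^2\ls1+\alpha_k^2$. From \eqref{eq:slice} and \eqref{eq:mollified} we obtain
\[|v(Y_{k+1})|\ls v(Y_k)\cdot\xi+CI_k\ls(1+\alpha_k^2)^{1/2}\,|v(Y_k)|+CI_k .\]
The product of all the factors $(1+\alpha_k^2)^{1/2}$ is at most $\exp(1)<3$, so that
\begin{equation}\label{eq:chain}|v(x)|\ls3\,|v(Y_0)|+C\sum_{k=0}^NI_k .\end{equation}

It remains to see that the points are well spread. The map $(t,\eta)\mapsto st(\theta+\alpha_k\eta)$ is injective, with Jacobian $(\alpha_kt)^{d-1}$, and $A_\theta$ has measure at least $c$. Conditionally on $Y_{k+1}$, and hence also unconditionally,
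\begin{equation}\label{eq:density}Y_k\text{ has a density bounded by }C\alpha_k^{1-d}r_k^{-d}.\end{equation}
The same change of variables gives
\[\mathbb E\,[I_k\mid Y_{k+1}]\ls C\alpha_k^{1-d}\int_{B(x,2r_k)}\frac{b_k(z)}{|z-Y_{k+1}|^{d-1}}\dd z .\]
For $k<N$ we average over $Y_{k+1}\in B(x,r_k)$. Using \eqref{eq:density} at the index $k+1$, the inequality $\alpha_{k+1}\gs\alpha_k/2$, and $\int_{B(x,r_k)}|z-y|^{1-d}\dd y\ls Cr_k$, we arrive at
\[\mathbb E\,I_k\ls C\alpha_k^{2-2d}\,r_k^{1-d}\,\beta_k(B_k).\]
This holds for $k=N$ too, because $b_N\ls Cr_N^{-d}\beta_N(B_N)$. Therefore $\mathbb E\sum_kI_k\ls C\mathcal E_N(x)$.

With probability at least $1/2$, the sum $\sum_kI_k$ does not exceed twice its expectation. On that event, \eqref{eq:chain} places $Y_0$ in the set appearing in \eqref{eq:levelsets}, and \eqref{eq:density} with $k=0$ gives the lower bound for its measure. Finally, \eqref{eq:markov} follows by integrating $|v|$ over this set, since $\|v\|_{L^1(B(x,2R))}\ls\|u\|_{L^1(\Omega)}$.
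\end{proof}

By \eqref{eq:split} with $q=2d$, H\"older's inequality and Proposition \ref{prop:stability}, the two contributions to \eqref{eq:error} satisfy
\begin{equation}\label{eq:twoterms}
r_k^{1-d}\int_{B(x,3r_k)}|e|\dd y\ls Cr_k^{1/2},\qquad r_k^{1-d}\int_{B(x,3r_k)}a_{12r_k}^2\dd\mu\ls Cr_k^{3-d}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
The angles $\alpha_k=1/(k+1)$ are admissible for every $N$. For $d=2$, \eqref{eq:twoterms} gives
\[\mathcal E_N(x)\ls C\sum_{k=0}^\infty(k+1)^4\big(r_k^{1/2}+r_k\big)\ls C .\]
By \eqref{eq:markov}, the fields $u_{r_N}$ are bounded on $\Omega'$ uniformly in $N$. They converge to $u$ in $L^1(\Omega')$, which proves the theorem.
\end{proof}

As a first consequence, the plastic strain cannot concentrate at any interior point more strongly than it does along a line.

\begin{cor}\label{cor:morrey}
If $d=2$ and $\Omega'\Subset\Omega$, then $|Eu|(B(x,r))\ls Cr$ for all $x\in\Omega'$ and all small $r$.
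\end{cor}
\begin{proof}
Let $B=B(x,2r)$, and let $\psi\in C_c^\infty(B;[0,1])$ equal one on $B(x,r)$, with $|\nabla\psi|\ls C/r$. Let $\bar\sigma$ be the average of $\Pj^\perp\sigma$ over $B$. By \eqref{eq:equilibrium} and Ne\v cas' inequality, $\|\sigma-\bar\sigma\|_{L^2(B)}\ls Cr$. Since $\bar\sigma$ is constant and $\bar\sigma:g=0$, identity \eqref{eq:pairing} remains true with $\sigma-\bar\sigma$ in place of $\sigma$. Using $\Pj\sigma:\Pj\eps\gs(|\Pj\eps|-t_0)/2$ and the boundedness of $u$, we find
\[|\Pj Eu|(B(x,r))\ls Cr^2+C\|\sigma-\bar\sigma\|_{L^2(B)}\Big(\|\Pj^\perp\eps\|_{L^2(B)}+r^{-1}\|u\|_{L^2(B)}\Big)\ls Cr .\]
The part $\Pj^\perp Eu$ is estimated by the Cauchy--Schwarz inequality.
\end{proof}

It is shown in \cite{BecEitGme24} that a relaxed minimizer of $\int_\Omega\sqrt{1+|Eu|^2}$ on $\BD(\Omega)$ belongs to $W^{1,1}_\loc$ provided that it is locally bounded. Relaxed minimizers are local minimizers of \eqref{eq:energy} with $\Pj=\Id$ and $f=0$, so Theorem \ref{thm:plane} gives:

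\begin{cor}\label{cor:sobolev}
If $d=2$, every relaxed minimizer of the area-type functional on $\BD(\Omega)$ belongs to $W^{1,1}_\loc(\Omega;\R^2)$.
\end{cor}

In plasticity no such improvement is possible, and the restriction to interior subdomains is necessary.

\begin{example}\label{ex:slip}
Consider Hencky plasticity on the unit disc with $f=0$, $\ell=1$ and $w(0)=0$. Let $u(x)=a(x_2)e_1$, where
\[a(t)=2t+1_{\{t>0\}}+(1-t)^{-1/4}.\]
The horizontal chord at height $t$ has length at most $C(1-t)^{1/2}$, so $u\in U(\Omega)$. The constant stress $\sigma=\sqrt2\,e_1\odot e_2$ satisfies $W(M)\gs\sigma:M-1/2$ and $|M|\gs\sigma:M$ for all $M$, with equality at $M=\eps$ and $M=g$, respectively. Since $\int\sigma:\mathrm dEv=0$ for compactly supported $v$, the field $u$ is a local minimizer. It jumps across $\{x_2=0\}$, where Corollary \ref{cor:morrey} is sharp, and it is unbounded near the boundary point $(0,1)$.
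\end{example}

\section{Higher dimensions}\label{sec:higher}
For $d=3$ the second bound in \eqref{eq:twoterms} no longer decays, and each scale contributes to \eqref{eq:error}. The number of scales is only logarithmic, however. We keep the notation of Section \ref{sec:bounded}. The two propositions below together prove Theorem \ref{thm:higher}.

\begin{prop}\label{prop:three}
If $d=3$, then $\|u_{r_N}\|_{L^\infty(\Omega')}\ls C(N+1)^4$ for all $N$, and $\exp(c|u|^{1/4})\in L^1(\Omega')$ for some $c>0$.
\end{prop}
\begin{proof}
Take $\alpha_k=(N+1)^{-1/2}$ for all $k\ls N$. These angles are admissible, and by \eqref{eq:twoterms} each of the $N+1$ terms of \eqref{eq:error} is at most $C(N+1)^3$. The first claim follows from \eqref{eq:markov}. Together with \eqref{eq:approx}, it gives
\[\big|\{x\in\Omega'\mid|u(x)|>C(N+1)^4+1\}\big|\ls\|u-u_{r_N}\|_{L^1(\Omega')}\ls C2^{-N}\]
for all large $N$. The second claim now follows from the layer-cake formula.
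\end{proof}

In general dimension we use that \eqref{eq:stability} bounds the sum over disjoint balls, and not just each ball separately. Let
\[\nu_k=r_k^{-2}a_{12r_k}^2\,\mu\quad\text{restricted to }\Omega'',\]
so that $\nu_k(\Omega'')\ls C$. With $\alpha_k=1/(k+1)$, estimate \eqref{eq:markov} and the first bound in \eqref{eq:twoterms} give
\begin{equation}\label{eq:potential}
\sup_N|u_{r_N}(x)|\ls C+C\sum_{k=0}^\infty(k+1)^{2d}\,r_k^{3-d}\,\nu_k\big(B(x,3r_k)\big)\qquad\text{for all }x\in\Omega' .
\end{equation}

\begin{prop}\label{prop:high}
If $d\gs4$, then $u\in L^q(\Omega';\R^d)$ for $1\ls q<d/(d-3)$.
\end{prop}
\begin{proof}
By Young's inequality for convolutions, the function $x\mapsto\nu_k(B(x,3r_k))$ has $L^q$ norm at most $Cr_k^{d/q}$. The series in \eqref{eq:potential} therefore converges in $L^q$ whenever $3-d+d/q>0$. Since $u_{r_N}\to u$ almost everywhere, the claim follows.
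\end{proof}

\begin{remark}
For $d\gs3$, the left hand side of \eqref{eq:potential} is finite outside a set of Hausdorff dimension at most $d-3$. Indeed, let $\gamma>d-3$. By a Vitali argument, the set of $x\in\Omega'$ with $\nu_k(B(x,3r_k))\gs r_k^\gamma$ is covered by $Cr_k^{-\gamma}$ balls of radius $15r_k$. The points lying in infinitely many of these sets thus form a set of dimension at most $\gamma$, and at all other points the series converges.
\end{remark}

\begin{remark}\label{rem:open}
In dimension three, \eqref{eq:potential} would give boundedness if the masses $\nu_k(B(x,3r_k))$ decayed like $k^{-8}$, uniformly in $x$. Proposition \ref{prop:stability} only shows that they are bounded, and we do not know whether such a decay holds. We make no claim that the exponent $1/4$ in Theorem \ref{thm:higher} is optimal.
\end{remark}

\end{document}
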